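\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\htt}{\operatorname{ht}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\At}{I^{\mathrm{At}}}
\newcommand{\Gs}{\mathrm{G}}
\newcommand{\wcal}{\mathcal W}

\title[A bound for the height of scattered $C^*$-algebras]{A ZFC bound for Radon--Nikod\'ym compacta and the height of scattered $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that every scattered $C^*$-algebra of countable width has height less than $\omega_5$, however large the continuum is. This follows from a topological theorem: no Radon--Nikod\'ym compact space has a strictly decreasing $\omega_5$-sequence of separable closed sets. We also show that a Radon--Nikod\'ym compact space of countable spread has weight at most $\omega_4$, and that a regular, scattered, countably tight, initially $\omega_4$-compact space is compact.
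\end{abstract}

\maketitle

\section{\bf Introduction}

A non-zero projection $e$ in a $C^*$-algebra $A$ is {\em minimal} if $eAe=\mathbb Ce$. The $C^*$-subalgebra $\At(A)$ generated by the minimal projections is an ideal of $A$. The algebra $A$ is {\em scattered} if each of its non-zero quotients has a minimal projection. In that case there is a unique continuous, strictly increasing sequence of closed ideals $\langle I_\al:\al\le\htt(A)\rangle$ with $I_0=\{0\}$, $I_{\htt(A)}=A$ and
$$I_{\al+1}/I_\al=\At(A/I_\al)\quad\text{for }\al<\htt(A).$$
We call $\htt(A)$ the {\em height} of $A$ and $I_{\al+1}/I_\al$ its $\al^{th}$ {\em level}. For an infinite cardinal $\ka$, we say that $A$ has {\em width} at most $\ka$ if every level has a dense subset of size at most $\ka$. For these notions and their basic properties, see Ghasemi and Koszmider \cite{gk}.

The commutative scattered $C^*$-algebras are the algebras $C_0(X)$ with $X$ locally compact, Hausdorff and scattered, and for them one recovers the Cantor--Bendixson height and width of $X$. Throughout the paper, spaces are Hausdorff, $\ka$ is an infinite cardinal and $\ka^{+n}$ is its $n^{th}$ successor.

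\subsection*{Earlier results and the main theorem}
How tall can an algebra of countable width be? Such an algebra acts faithfully on a separable Hilbert space, so its height is less than $(2^\om)^+$. In the commutative case, Juh\'asz and Weiss \cite{jw} obtained all heights below $\om_2$ in ZFC. Baumgartner and Shelah \cite{bs} forced an example of height $\om_2$, and Mart\'{\i}nez \cite{ma} forced examples of all heights below $\om_3$. Restrictions beyond the trivial one are known in particular models. Just \cite{ju} showed that height $\om_2$ does not occur after adding Cohen reals to a model of CH. Juh\'asz, Shelah, Soukup and Szentmikl\'ossy \cite{jsss} showed that after adding Cohen reals to any model $V$, a locally compact scattered space has at most $(2^\om)^V$ countable levels.

Ghasemi and Koszmider \cite{gk} constructed fully noncommutative algebras of countable width and height $\om_1$. They asked whether noncommutativity opens new possibilities, and singled out the case of countable width and height $\om_3$. We know of no published upper bound for the height that is independent of the size of the continuum, with or without commutativity. Our main result shows that such a bound exists.

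\begin{theorem}\label{tm:cstar}
A scattered $C^*$-algebra has at most $\ka^{+4}$ levels of density $\le\ka$. In particular, every scattered $C^*$-algebra of countable width has height less than $\om_5$.
\end{theorem}

So the height cannot be made arbitrarily large by enlarging the continuum. We do not decide whether the heights $\om_3$ and $\om_4$ can occur. However, Theorem \ref{tm:ccc} below shows that c.c.c.\ forcing over a model of CH cannot produce them.

\subsection*{Radon--Nikod\'ym compacta}
Theorem \ref{tm:cstar} will be derived from a result about the following class of spaces, introduced by Arvanitakis \cite{ar}.

\begin{definition}\label{df:qrn}
A compact space $K$ is {\em quasi Radon--Nikod\'ym} (briefly, {\em quasi RN}) if there is a lower semicontinuous function $\rho:K\times K\rightarrow[0,\infty)$ satisfying the following conditions:
\begin{enumerate}[(1)]
\item $\rho(x,y)=\rho(y,x)$, and $\rho(x,y)=0$ iff $x=y$,
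\item for every non-empty closed $H\subset K$ and every $\varepsilon>0$ there is an open $W\subset K$ with $W\cap H\ne\emptyset$ and $\diam(W\cap H)\le\varepsilon$.
\end{enumerate}
Here $\diam E=\sup\{\rho(x,y):x,y\in E\}$.
\end{definition}

By a theorem of Namioka \cite{na}, the Radon--Nikod\'ym compacta are the spaces for which $\rho$ can be taken to be a metric. For instance, the discrete metric shows that every compact scattered space is quasi RN. The facts from functional analysis that we need are the following.

\begin{theorem}\label{tm:known}
\leavevmode
\begin{enumerate}[(a)]
\item {\rm(\cite{np})} If $X$ is an Asplund space, then the unit ball $B_{X^*}$ with the weak$^*$ topology satisfies Definition \ref{df:qrn} with $\rho(\varphi,\psi)=\|\varphi-\psi\|$.
\item {\rm(\cite{ch}, \cite{st})} The dual of a scattered $C^*$-algebra has the Radon--Nikod\'ym property, and so the algebra is an Asplund space.
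\item {\rm(\cite[Theorem 1.4]{gk})} Every non-zero $C^*$-subalgebra $B$ of a scattered $C^*$-algebra has a projection that is minimal in $B$.
\end{enumerate}
\end{theorem}

The general theorem reads as follows.

\begin{theorem}\label{tm:chain}
A quasi RN compact space has no strictly decreasing sequence $\langle H_\al:\al<\ka^{+5}\rangle$ of closed sets of density $\le\ka$.
\end{theorem}

The hypothesis on the space cannot be dropped. If $2^\om\ge\om_5$, then the sets $\{x\in 2^{\om_5}:x\restriction\al=0\}$, for $\al<\om_5$, are closed, separable and strictly decreasing.

Apart from Theorem \ref{tm:cstar}, we will draw three consequences from Theorem \ref{tm:chain}. The first one is the Banach space form of the bound.

\begin{theorem}\label{tm:asplund}
If $\langle Y_\al:\al<\ka^{+5}\rangle$ is a strictly increasing sequence of closed subspaces of an Asplund space $X$, then some quotient $X/Y_\al$ admits no linear isometric embedding into $\ell_\infty(\ka)$.
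\end{theorem}

The second one compares weight with spread. Recall that a space has {\em spread} $\le\ka$ if its discrete subspaces have size $\le\ka$. Brech and Koszmider \cite{bk} showed that there can be a hereditarily separable compact scattered space of weight $\om_2$. So the weight of a Radon--Nikod\'ym compactum can be two cardinals above its spread. It can never be five cardinals above it.

\begin{theorem}\label{tm:spread}
A quasi RN compact space of spread $\le\ka$ has weight $\le\ka^{+4}$.
\end{theorem}

For the third one, recall that a space is {\em initially $\lambda$-compact} if each of its open covers of size $\le\lambda$ has a finite subcover. Dow and van Douwen asked whether every regular, initially $\om_1$-compact space of countable tightness is compact. Consistent counterexamples were found by Rabus \cite{ra} and by Juh\'asz and Soukup \cite{js}, and both are scattered. For scattered spaces the answer becomes positive if $\om_1$ is replaced by $\om_4$.

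\begin{theorem}\label{tm:initial}
Every regular, scattered, initially $\ka^{+4}$-compact space of tightness $\le\ka$ is compact.
\end{theorem}

In a large class of generic extensions, the same argument gives bounds that are two cardinals lower.

\begin{theorem}\label{tm:ccc}
Assume that $2^\om\le\om_2$. Then the following statements hold in every c.c.c.\ generic extension:
\begin{enumerate}[(a)]
\item every scattered $C^*$-algebra of countable width has height less than $\om_3$,
\item every quasi RN compact space of countable spread has weight at most $\om_2$.
\end{enumerate}
\end{theorem}

Both bounds in Theorem \ref{tm:ccc} are optimal, since the spaces of \cite{ma} and \cite{bk} can be added by c.c.c.\ forcing over suitable models of CH.

\subsection*{The connection with club guessing}
The pattern of our proof comes from Shelah's theorem that $2^{\aleph_\om}<\aleph_{\om_4}$ when $\aleph_\om$ is a strong limit cardinal (see \cite{sh} and \cite{bm}). There, one builds a continuous sequence of ordinals that is closed under bounds computed from a family of small sets fixed in advance. One then uses the fact that this family guesses a club determined by the supremum of the sequence. Larson and Lambie-Hanson \cite{ll} obtained a related bound for strongly increasing sequences in ${}^\om\om$.

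In our setting the supremum determines a regressive function rather than a club. We must guess subsets of a stationary set on which this function is bounded. Lemma \ref{lm:guess} does this by adapting the stabilization argument from Shelah's proof of club guessing. Since we take suprema of $\om_2$ regressive functions, we have to work with points of cofinality $\om_3$ in $\om_4$. This is the reason for the value $\om_5$.

\section{\bf Chains of closed sets}

In this section we prove Theorems \ref{tm:cstar} and \ref{tm:chain}--\ref{tm:ccc}. One combinatorial lemma is left for Section \ref{sc:guess}.

\subsection*{Plan of the proof}
Suppose that $\langle H_\al\rangle$ is a long decreasing sequence of separable closed sets. We cover a dense part of each $H_\al$ by countably many open sets whose traces on $H_\al$ have small diameter. A continuous function $f$ oscillates little on these traces, and the diameter needed for this does not depend on $\al$. By compactness, at suitable limit ordinals $\al$ it also oscillates little on the traces of the same open sets on some $H_\be$ with $\be<\al$. In this way $f$ gives rise to a regressive function.

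For a fixed $\be$, these constraints are recorded by sets of pairs from a countable dense subset of $H_\be$. So we can find countably many indices whose constraints imply the constraint of a later index $\al$. If this countable set was guessed in advance, then $f$ can be replaced by a function that obeys the same constraints and vanishes on $H_\al$. This will be impossible.

\subsection*{Guessing regressive functions}
For regular cardinals $\theta<\mu$ we write $S^\mu_\theta=\{i<\mu:\cf(i)=\theta\}$. A function $g:S^\mu_\theta\rightarrow\mu$ is {\em regressive} if $g(i)<i$ for all $i\in S^\mu_\theta$.

\begin{definition}\label{df:guess}
Assume that $\ka<\theta<\mu$, where $\theta$ and $\mu$ are regular. Let $\bar t=\langle t_j:j<\mu\rangle$ be a sequence of subsets of $S^\mu_\theta$, each of size $\le\ka$.

\vspace{1mm}\noindent (a) We say that $\bar t$ {\em guesses} a regressive function $g$ on $S^\mu_\theta$ if there are an ordinal $\be<\mu$ and a sequence $\langle j_\nu:\nu<\ka^+\rangle$ of ordinals below $\mu$ such that for all $\nu<\nu'<\ka^+$:
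\begin{enumerate}[(G1)]
\item $g(i)\le\be<i$ for every $i\in t_{j_\nu}$,
\item $t_{j_\nu}\subset t_{j_{\nu'}}$,
\item some element of $t_{j_{\nu+1}}$ is greater than all elements of $t_{j_\nu}\cup\{j_\nu\}$.
\end{enumerate}

\vspace{1mm}\noindent (b) $\Gs(\ka,\theta,\mu)$ is the statement that some such sequence $\bar t$ guesses every regressive function on $S^\mu_\theta$.
\end{definition}

\begin{lemma}\label{lm:guess}
$\Gs(\ka,\ka^{+3},\ka^{+4})$ holds for every infinite cardinal $\ka$.
\end{lemma}

\begin{lemma}\label{lm:guessccc}
If $2^\om\le\om_2$, then $\Gs(\om,\om_1,\om_2)$ holds in every c.c.c.\ generic extension.
\end{lemma}

\begin{lemma}\label{lm:main}
Assume $\Gs(\ka,\theta,\mu)$, and let $K$ be a quasi RN compact space. Then there is no strictly decreasing sequence $\langle H_\al:\al<\mu^+\rangle$ of closed subsets of $K$ such that
\begin{enumerate}[(i)]
\item every $H_\al$ has density $\le\ka$,
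\item $H_\al=\bigcap_{\ga<\al}H_\ga$ whenever $\cf(\al)=\theta$.
\end{enumerate}
\end{lemma}

All our theorems will follow from these three lemmas. Lemma \ref{lm:guess} is proved in Section \ref{sc:guess}, and we deal with the other two now.

\begin{proof}[\bf Proof of Lemma \ref{lm:guessccc}]
Let $S=S^{\om_2}_{\om_1}$. This set is the same in the ground model $V$ and in the extension. In $V$ we have $\om_2^{\,\om}=\om_2$, so there is an enumeration $\bar t=\langle t_j:j<\om_2\rangle\in V$ of the countable subsets of $S$ that belong to $V$.

Let $g$ be a regressive function on $S$ in the extension. By the c.c.c., there is a function $F\in V$ such that $F(i)$ is a countable subset of $i$ containing $g(i)$, for every $i\in S$. Then $h(i)=\sup F(i)$ defines a regressive function $h\in V$ with $g\le h$.

We continue in $V$. By Fodor's lemma, there is $\be<\om_2$ for which $Z=\{i\in S:h(i)\le\be<i\}$ is unbounded in $\om_2$. By recursion on $\nu<\om_1$, choose $j_\nu$ with $t_{j_\nu}=\{i_\eta:\eta<\nu\}$, and then choose $i_\nu\in Z$ above all elements of $t_{j_\nu}\cup\{j_\nu\}$. Then $\be$ and $\langle j_\nu:\nu<\om_1\rangle$ satisfy (G1)--(G3) for $g$.
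\end{proof}

\subsection*{Topological preparation}
Fix a quasi RN compact space $K$ and a function $\rho$ as in Definition \ref{df:qrn}. A lower semicontinuous function attains its minimum on every non-empty compact set. Hence we have:

\begin{itemize}
\item[$(*)$] if $C\subset K\times K$ is closed and disjoint from the diagonal, then there is an integer $n\ge1$ such that $\rho(x,y)>1/n$ for all $(x,y)\in C$.
\end{itemize}

A space has {\em cellularity} $\le\ka$ if every family of pairwise disjoint non-empty open sets has size $\le\ka$. This holds if its density or its spread is $\le\ka$. The next lemma is standard, and we include its proof.

\begin{lemma}\label{lm:cell}
Let $H\subset K$ be a closed set of cellularity $\le\ka$.
\begin{enumerate}[(a)]
\item For every $n\ge1$ there is a family $\wcal_n$ of at most $\ka$ open subsets of $K$, each meeting $H$, such that $H\cap\bigcup\wcal_n$ is dense in $H$ and $\diam(\overline W\cap H)\le1/n$ for all $W\in\wcal_n$.
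\item $H$ has density $\le\ka$.
\end{enumerate}
\end{lemma}

\begin{proof}[\bf Proof]
(a) Consider the open sets $W$ with $W\cap H\neq\emptyset$ and $\diam(\overline W\cap H)\le1/n$. Let $\wcal_n$ be a maximal family of such sets whose traces on $H$ are pairwise disjoint. Then $|\wcal_n|\le\ka$.

Let $U$ be an open set meeting $H$. By Definition \ref{df:qrn}(2), applied to $\overline{U\cap H}$, there is an open set $U'$ such that $U'\cap U\cap H$ is non-empty and has diameter $\le1/n$. Choose an open set $W$ that meets $H$ and satisfies $\overline W\subset U'\cap U$. By maximality, $W\cap H$ meets a member of $\wcal_n$. So $U\cap H$ meets $\bigcup\wcal_n$.

(b) Form a set $D$ by picking a point of $W\cap H$ for each $W\in\bigcup_n\wcal_n$. Let $U$ be an open set meeting $H$, and choose an open set $U_0$ meeting $H$ with $\overline{U_0}\subset U$. Let $n$ be given by $(*)$ for $\overline{U_0}\times(K\setminus U)$. Some $W\in\wcal_n$ meets $U_0\cap H$, and then $W\cap H\subset U$. Thus $D\cap U\neq\emptyset$.
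\end{proof}

For Cantor--Bendixson levels, the following observation is due to Mart\'{\i}nez and Soukup \cite[Proposition 1.1]{ms}.

\begin{lemma}\label{lm:limit}
Let $\langle H_\ga:\ga<\al\rangle$ be a decreasing sequence of closed subsets of $K$ of density $\le\ka$, where $\cf(\al)>\ka^+$. Then $H=\bigcap_{\ga<\al}H_\ga$ has density $\le\ka$.
\end{lemma}

\begin{proof}[\bf Proof]
Suppose not. By Lemma \ref{lm:cell}(b) and the regularity of $K$, there are open sets $W_\xi$, for $\xi<\ka^+$, which meet $H$ and satisfy $\overline{W_\xi}\cap\overline{W_\eta}\cap H=\emptyset$ for $\xi\ne\eta$. By compactness, each set $\overline{W_\xi}\cap\overline{W_\eta}$ with $\xi\neq\eta$ misses some $H_\ga$. As $\cf(\al)>\ka^+$, a single $\ga<\al$ works for all pairs. Then the sets $W_\xi\cap H_\ga$ are non-empty and pairwise disjoint, although $H_\ga$ has density $\le\ka$.
\end{proof}

\subsection*{The main argument}

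\begin{proof}[\bf Proof of Lemma \ref{lm:main}]
Suppose that $\langle H_\al:\al<\mu^+\rangle$ is strictly decreasing and satisfies (i) and (ii). Put $S=S^\mu_\theta$, and let $\langle t_j:j<\mu\rangle$ witness $\Gs(\ka,\theta,\mu)$. For each $\al<\mu^+$ fix a dense set $D_\al\subset H_\al$ of size $\le\ka$. Fix also families $\wcal(\al,n)$, for $n\ge1$, given by Lemma \ref{lm:cell}(a) for $H_\al$.

Let $R\subset K\times K$. We say that a continuous function $f:K\rightarrow[0,1]$ {\em respects} $R$ if $|f(x)-f(y)|\le1/4$ for all $(x,y)\in R$. For $x\in K$ and $\ga<\mu^+$, we say that $x$ is {\em $R$-separated from} $H_\ga$ if there is a continuous $f:K\rightarrow[0,1]$ that respects $R$, vanishes on $H_\ga$ and satisfies $f(x)>1/2$. This property persists when $\ga$ increases. Since $|D_\al|\le\ka$ and $\mu^+$ is regular, for every $\al<\mu^+$ and every $R$ there is an ordinal $b(\al,R)<\mu^+$ such that:

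\begin{itemize}
\item[$(**)$] if $x\in D_\al$ is $R$-separated from $H_\ga$ for some $\ga<\mu^+$, then $x$ is $R$-separated from $H_{b(\al,R)}$.
\end{itemize}

We define a strictly increasing continuous sequence $\langle\de_l:l<\mu\rangle$ of ordinals below $\mu^+$. Put $\de_0=0$, and take suprema at limit steps. Assume that $\de_k$ is defined for all $k\le l$. Whenever $\be,j\le l$, $t_j\subset l+1$ and $n\ge1$, the set
\begin{equation}\label{eq:R}
R(\be,j,n)=\bigcup\bigl\{(W\cap D_{\de_\be})\times(W\cap D_{\de_\be}):k\in t_j,\ W\in\wcal(\de_k,n)\bigr\}
\end{equation}
is already determined, and it does not depend on $l$. There are fewer than $\mu$ such triples $(\be,j,n)$. So we can choose $\de_{l+1}<\mu^+$ with $\de_{l+1}>\de_l$ and
\begin{equation}\label{eq:bound}
\de_{l+1}>b\bigl(\de_\be,R(\be,j,n)\bigr)\quad\text{for all these triples.}
\end{equation}

Let $\de=\sup_{l<\mu}\de_l$. Then $\de<\mu^+$. Pick $p\in H_\de\setminus H_{\de+1}$ and a continuous function $f^*:K\rightarrow[0,1]$ that vanishes on $H_{\de+1}$ and satisfies $f^*(p)=1$. By $(*)$, there is $n\ge1$ such that for all $x,y\in K$,
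\begin{equation}\label{eq:unif}
\rho(x,y)\le1/n\quad\text{implies}\quad|f^*(x)-f^*(y)|<1/4.
\end{equation}
This $n$ is fixed for the rest of the proof.

\begin{claim}\label{cl:regressive}
There is a regressive function $g$ on $S$ such that $|f^*(x)-f^*(y)|<1/4$ whenever $i\in S$, $W\in\wcal(\de_i,n)$ and $x,y\in W\cap H_{\de_{g(i)}}$.
\end{claim}

\begin{proof}[\bf Proof]
Let $i\in S$. As $\cf(\de_i)=\theta$, condition (ii) gives $H_{\de_i}=\bigcap_{l<i}H_{\de_l}$. For $W\in\wcal(\de_i,n)$ and $l\le i$, consider the compact set
$$C_l(W)=\{(x,y):x,y\in\overline W\cap H_{\de_l}\text{ and }|f^*(x)-f^*(y)|\ge1/4\}.$$
These sets decrease with $l$, and $\bigcap_{l<i}C_l(W)=C_i(W)$. Moreover, $C_i(W)=\emptyset$ by \eqref{eq:unif}, because $\diam(\overline W\cap H_{\de_i})\le1/n$. Hence $C_l(W)=\emptyset$ for some $l<i$. Since $|\wcal(\de_i,n)|\le\ka<\cf(i)$, one ordinal $l<i$ works for all $W$, and we let $g(i)=l$.
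\end{proof}

Let $\be$ and $\langle j_\nu:\nu<\ka^+\rangle$ satisfy (G1)--(G3) for $g$. Write $D=D_{\de_\be}$ and $R_\nu=R(\be,j_\nu,n)$. By (G2), the sets $R_\nu$ form an increasing $\ka^+$-sequence of subsets of $D\times D$. As $|D\times D|\le\ka$, there is $\nu<\ka^+$ with $R_\nu=R_{\nu+1}$. We denote this set by $R$.

If $k\in t_{j_\nu}$, then $g(k)\le\be$ by (G1), and so $D\subset H_{\de_{g(k)}}$. Therefore, by Claim \ref{cl:regressive} and \eqref{eq:R},
\begin{equation}\label{eq:respects}
f^*\text{ respects }R.
\end{equation}

By (G3), there is $i\in t_{j_{\nu+1}}$ above all elements of $t_{j_\nu}\cup\{j_\nu\}$. Also $i>\be$ by (G1). Since $\cf(i)>\ka\ge|t_{j_\nu}|$, there is $l<i$ with $\be,j_\nu\le l$ and $t_{j_\nu}\subset l+1$. So \eqref{eq:bound} yields
\begin{equation}\label{eq:late}
b(\de_\be,R)<\de_i.
\end{equation}

The open set $O=\{x\in K:f^*(x)>1/2\}$ meets $H_{\de_i}$, because it contains $p$. Hence there are $W\in\wcal(\de_i,n)$ and a point $z\in O\cap W\cap H_{\de_i}$. Since $i\in t_{j_{\nu+1}}$ and $R=R_{\nu+1}$, we have
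\begin{equation}\label{eq:square}
(W\cap D)\times(W\cap D)\subset R.
\end{equation}

Note that $z\in H_{\de_\be}=\overline D$. So we can pick $x\in O\cap W\cap D$. By \eqref{eq:respects}, the function $f^*$ shows that $x$ is $R$-separated from $H_{\de+1}$. By $(**)$ and \eqref{eq:late}, $x$ is then $R$-separated from $H_{\de_i}$. Let $f$ be a function witnessing this. Then $f(z)=0$. Using again that $z\in W\cap\overline D$, we find $y\in W\cap D$ with $f(y)<1/4$.

Now $(x,y)\in R$ by \eqref{eq:square}, while $f(x)-f(y)>1/4$. This contradicts the fact that $f$ respects $R$, and Lemma \ref{lm:main} is proved.
\end{proof}

\subsection*{Proofs of the theorems}

\begin{proof}[\bf Proof of Theorem \ref{tm:chain}]
Suppose that $\langle H_\al:\al<\ka^{+5}\rangle$ is a counterexample. Put $H'_\al=\bigcap_{\ga<\al}H_\ga$ if $\cf(\al)=\ka^{+3}$, and $H'_\al=H_\al$ otherwise. If $\ga<\al$, then $H'_\al\subset H_{\ga+1}\subsetneq H_\ga\subset H'_\ga$. So the new sequence is strictly decreasing. Its terms have density $\le\ka$ by Lemma \ref{lm:limit}. The terms with successor index are unchanged, so $H'_\al=\bigcap_{\ga<\al}H'_\ga$ whenever $\cf(\al)=\ka^{+3}$. This contradicts Lemmas \ref{lm:guess} and \ref{lm:main}, with $\theta=\ka^{+3}$ and $\mu=\ka^{+4}$.
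\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{tm:asplund}]
By Theorem \ref{tm:known}(a), $B_{X^*}$ is a quasi RN compact space in the weak$^*$ topology. The closed sets $H_\al=B_{X^*}\cap Y_\al^{\perp}$ are strictly decreasing by the Hahn--Banach theorem, and $H_\al$ is homeomorphic to the dual unit ball of $X/Y_\al$.

Suppose that $X/Y_\al$ embeds isometrically into $\ell_\infty(\ka)$. The coordinate functionals then give a $1$-norming subset of this ball of size $\le\ka$. By the bipolar theorem, their absolutely convex combinations with rational (or complex rational) coefficients are weak$^*$ dense in the ball. So $H_\al$ has density $\le\ka$. By Theorem \ref{tm:chain}, this cannot happen for all $\al<\ka^{+5}$.
\end{proof}

To pass to $C^*$-algebras we need one more lemma.

\begin{lemma}\label{lm:embed}
If $B$ is a scattered $C^*$-algebra and $I=\At(B)$ has density $\le\ka$, then there is a linear isometric embedding of $B$ into $\ell_\infty(\ka)$.
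\end{lemma}

\begin{proof}[\bf Proof]
The set $N=\{a\in B:aI=\{0\}\}$ is a closed two-sided ideal of $B$. Suppose that $N\ne\{0\}$. By Theorem \ref{tm:known}(c), there is a projection $e$ that is minimal in $N$. Since $eBe=e(eBe)e\subset eNe$, it is also minimal in $B$. Thus $e\in I\cap N$, which gives the contradiction $e=e^2=0$.

So $N=\{0\}$. The canonical $*$-homomorphism of $B$ into the multiplier algebra of $I$ is therefore injective, and hence isometric. In other words,
$$\|a\|=\sup\{\|ac\|:c\in I,\ \|c\|\le1\}\quad\text{for all }a\in B.$$
Choose a dense subset $P$ of the unit ball of $I$ and a $1$-norming set $\Phi\subset B_{I^*}$, both of size $\le\ka$. Then $a\mapsto\langle\varphi(ac):\varphi\in\Phi,\ c\in P\rangle$ is the required embedding.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{tm:cstar}]
Let $A$ be scattered, and let $L$ be the set of all $\al<\htt(A)$ such that $I_{\al+1}/I_\al$ has density $\le\ka$. For $\al\in L$, the quotient $A/I_\al$ is scattered, and it embeds isometrically into $\ell_\infty(\ka)$ by Lemma \ref{lm:embed}. The ideals $I_\al$ are strictly increasing, and $A$ is an Asplund space by Theorem \ref{tm:known}(b). So, by Theorem \ref{tm:asplund}, the order type of $L$ is less than $\ka^{+5}$.
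\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{tm:spread}]
Let $K$ be a quasi RN compact space of spread $\le\ka$. By Lemma \ref{lm:cell}(b), every closed subset of $K$ has density $\le\ka$.

For each $n\ge1$ we define a strictly decreasing sequence of closed sets $F^n_\xi$. Start with $F^n_0=K$ and take intersections at limit steps. If $F^n_\xi\neq\emptyset$, choose a non-empty relatively open set $P^n_\xi\subset F^n_\xi$ of diameter $\le1/n$, and put $F^n_{\xi+1}=F^n_\xi\setminus P^n_\xi$. By Theorem \ref{tm:chain}, the empty set is reached before step $\ka^{+5}$. Hence, for each $n$, the sets $P^n_\xi$ form a partition of $K$ into at most $\ka^{+4}$ pieces.

Let $U$ be open and let $x\in U$. If $n$ is given by $(*)$ for $\{x\}\times(K\setminus U)$, then the piece $P^n_\xi$ containing $x$ is a subset of $U$. So $K$ has a network of size $\le\ka^{+4}$. For compact spaces, the weight equals the network weight.
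\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{tm:ccc}]
In the extension, $\Gs(\om,\om_1,\om_2)$ holds by Lemma \ref{lm:guessccc}. By Lemma \ref{lm:main}, no quasi RN compact space has a strictly decreasing $\om_3$-sequence of separable closed sets that is continuous at limit ordinals.

If $A$ were a scattered $C^*$-algebra of countable width and height $\ge\om_3$, then the sets $B_{A^*}\cap I_\al^\perp$, for $\al<\om_3$, would form such a sequence. Indeed, they are separable by Lemma \ref{lm:embed} and the proof of Theorem \ref{tm:asplund}, and the sequence of ideals $I_\al$ is continuous. This proves (a).

For (b), note that the sequences $\langle F^n_\xi\rangle$ in the proof of Theorem \ref{tm:spread} are continuous. So they now reach the empty set before step $\om_3$, and the resulting network has size $\le\om_2$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{tm:initial}]
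Let $Z$ be a space as in the statement. All the hypotheses are inherited by closed subspaces. We first treat the case where $Z$ is locally compact.

\begin{claim}\label{cl:small}
Every closed non-compact set $F\subset Z$ has a closed non-compact subset of density $\le\ka$.
\end{claim}

\begin{proof}[\bf Proof]
Suppose that every subset of $F$ of size $\le\ka$ has compact closure. By recursion on $\xi<\ka^+$, choose an open set $U_\xi$ with compact closure such that $\overline{\{x_\eta:\eta<\xi\}}\subset U_\xi$, and then a point $x_\xi\in F\setminus\bigcup_{\eta\le\xi}U_\eta$. Such a point exists: otherwise, by initial compactness, finitely many of the sets $U_\eta$ would cover $F$, and $F$ would be compact.

By initial compactness again, there is a point $x\in\bigcap_{\xi<\ka^+}\overline{\{x_\eta:\xi\le\eta<\ka^+\}}$. Since the tightness is $\le\ka$, we have $x\in\overline{\{x_\eta:\eta<\xi\}}\subset U_\xi$ for some $\xi<\ka^+$. But $U_\xi$ contains no $x_\eta$ with $\eta\ge\xi$, a contradiction.
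\end{proof}

Assume that $Z$ is not compact. We construct a strictly decreasing sequence $\langle F_\al:\al<\ka^{+5}\rangle$ of closed non-compact sets of density $\le\ka$. At step $\al$, let $E=\bigcap_{\ga<\al}F_\ga$, where $E=Z$ if $\al=0$.

The set $E$ is not compact. For $\al>0$, suppose otherwise, and take an open set $U\supset E$ with compact closure. The sets $F_\ga\setminus U$, for $\ga<\al$, then form a decreasing family of at most $\ka^{+4}$ non-empty closed sets with empty intersection, which is impossible.

Now take an open set $U'$ with compact closure that meets $E$. Then $E\setminus U'$ is a closed, non-compact, proper subset of $E$, and Claim \ref{cl:small} provides $F_\al\subset E\setminus U'$. The one-point compactification $Z\cup\{\infty\}$ is scattered, hence quasi RN, and the sets $F_\al\cup\{\infty\}$ contradict Theorem \ref{tm:chain}.

\vspace{1mm}
It remains to show that $Z$ is always locally compact. Let $L$ be the open set of points that have a compact neighbourhood, and suppose that $L\ne Z$. Let $x$ be an isolated point of $Z\setminus L$. By regularity, $x$ has a closed neighbourhood $N$ with $N\setminus\{x\}\subset L$. If $U$ is an open set containing $x$, then $N\setminus U$ is closed in $Z$ and locally compact. So it is compact by the case already treated. It follows that $N$ is compact, contrary to $x\notin L$.
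\end{proof}

\section{\bf Proof of Lemma \ref{lm:guess}}\label{sc:guess}

Put $\theta=\ka^{+3}$, $\mu=\ka^{+4}$ and $S=S^\mu_\theta$.

For each $n<\om$ there is a family of at most $\ka^{+n}$ sets that is cofinal in $\langle[\ka^{+n}]^{\le\ka},\subset\rangle$. This follows by induction on $n$, because every subset of $\ka^{+(n+1)}$ of size $\le\ka$ is contained in an ordinal of cardinality $\ka^{+n}$. So we can fix a sequence $\langle A_m:m<\mu\rangle$ that is cofinal in $[\mu]^{\le\ka}$. We also fix a bijection $\pi:\mu\times\mu\rightarrow\mu$.

For a regressive function $h$ on $S$ and $\be<\mu$, let
$$Z(h,\be)=\{i\in S:h(i)\le\be<i\}.$$
To each such $h$ we assign the sequence $\bar t^{\,h}=\langle t^h_j:j<\mu\rangle$ given by
$$t^h_{\pi(m,\be)}=A_m\cap Z(h,\be)\quad\text{for }m,\be<\mu.$$
We will show that one of these sequences guesses every regressive function on $S$. Suppose not. For each regressive $h$, choose a regressive function $g_h$ that is not guessed by $\bar t^{\,h}$.

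Define functions $h_\xi$ on $S$, for $\xi\le\ka^{++}$, as follows:
\begin{enumerate}[(1)]
\item $h_0(i)=0$,
\item $h_{\xi+1}(i)=\max\{h_\xi(i),g_{h_\xi}(i)\}$,
\item $h_\xi(i)=\sup_{\eta<\xi}h_\eta(i)$ if $\xi$ is a limit ordinal.
\end{enumerate}
This sequence is pointwise non-decreasing. All its terms are regressive, since the elements of $S$ have cofinality greater than $\ka^{++}$. Let $h=h_{\ka^{++}}$. By Fodor's lemma, there is $\be<\mu$ such that $Z=Z(h,\be)$ is unbounded in $\mu$.

By recursion on $\nu<\ka^+$, choose ordinals $m_\nu$, $j_\nu$ and $i_\nu$ below $\mu$ such that:
\begin{enumerate}[(a)]
\item $A_{m_\nu}\supset\bigcup_{\eta<\nu}(A_{m_\eta}\cup\{i_\eta\})$,
\item $j_\nu=\pi(m_\nu,\be)$,
\item $i_\nu\in Z$, and $i_\nu$ is greater than all elements of $A_{m_\nu}\cup\{j_\nu\}$.
\end{enumerate}
This is possible because the union in (a) has size $\le\ka$. Let $A=\bigcup_{\nu<\ka^+}A_{m_\nu}$. Then $|A|\le\ka^+$.

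\begin{claim}\label{cl:stable}
There is $\xi<\ka^{++}$ such that $A\cap Z(h_\xi,\be)=A\cap Z$.
\end{claim}

\begin{proof}[\bf Proof]
The sets $Z(h_\xi,\be)$, for $\xi<\ka^{++}$, form a decreasing sequence, and their intersection is $Z$ by (3). So for each $i\in A\setminus Z$ there is $\xi_i<\ka^{++}$ with $i\notin Z(h_{\xi_i},\be)$. As $|A|\le\ka^+$, we can take $\xi<\ka^{++}$ above all the ordinals $\xi_i$.
\end{proof}

Fix $\xi$ as in Claim \ref{cl:stable}, and let $g=g_{h_\xi}$. By (b), for every $\nu<\ka^+$ we have
$$t^{h_\xi}_{j_\nu}=A_{m_\nu}\cap Z(h_\xi,\be)=A_{m_\nu}\cap Z.$$
We check that $\be$ and $\langle j_\nu:\nu<\ka^+\rangle$ satisfy Definition \ref{df:guess} for $\bar t^{\,h_\xi}$ and $g$. If $i\in Z$, then
$$g(i)\le h_{\xi+1}(i)\le h(i)\le\be<i,$$
which gives (G1). Condition (G2) follows from (a). Finally, $i_\nu\in A_{m_{\nu+1}}\cap Z$ by (a) and (c), and (c) shows that this ordinal is as required in (G3).

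Thus $\bar t^{\,h_\xi}$ guesses $g_{h_\xi}$, contrary to the choice of $g_{h_\xi}$. The proof of Lemma \ref{lm:guess} is complete. \qed

\end{document}
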